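\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,amsfonts,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\ii}{{\rm i}}
\newcommand{\eee}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Lee--Yang zeroes on $\Z^d$]{Lee--Yang zeroes of the Ising ferromagnet on $\Z^d$: H\"older continuity, level repulsion, and failure of the square-root law in three dimensions}
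\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Ising model; Lee--Yang zeroes; Yang--Lee edge singularity; H\"older continuity; random currents; Ursell functions}
\subjclass[2020]{Primary: 82B20, 30C15; Secondary: 82B27, 60K35}

\begin{abstract}
The Lee--Yang zeroes of the Curie--Weiss model have an explicit limiting density, which vanishes like a square root at the edge of its support. We study the same zeroes for the nearest-neighbour Ising model on $\Z^d$. In every dimension and at every temperature, we prove that their limiting distribution gives mass $O(|I|^{d/(d+1)})$ to an interval $I$. On the torus of side length $n$, distinct zeroes are at distance at least $c\,n^{-d-1}$. Both exponents are optimal for $d=1$. For $d=3$, and at every temperature above the critical one, we prove that the square-root law is false: at distance $\eps$ from the Yang--Lee edge, the susceptibility is at least $c\,\eps^{-1/2}\log^{1/4}(1/\eps)$. In particular, if the zeroes obey a pure power law at the edge, then its exponent is strictly smaller than the mean-field one. The proofs use exact identities for a positive measure on clusters, which remains available in an imaginary magnetic field.
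\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lee--Yang zeroes of the Ising model}
Let $V$ be a finite graph and let $\beta>0$. In the external field $h=\ii\theta$, the Ising ferromagnet on $V$ has partition function
\begin{equation}\label{eq:Z}
Z_V(\theta)=2^{-|V|}\sum_{\sigma\in\{\pm1\}^V}\exp\Big\{\beta\sum_{\{x,y\}\text{ edge}}\sigma_x\sigma_y+\ii\theta\sum_{x\in V}\sigma_x\Big\}.
\end{equation}
This is a trigonometric polynomial in $\theta$, and by the theorem of Lee and Yang~\cite{LY} all its zeroes are real. Counted with multiplicities, $|V|$ of them lie in each interval $[t,t+\pi)$. Let
$$
\nu_V=\frac1{|V|}\sum_{t\in\R:\,Z_V(t)=0}\delta_t,
\qquad
a_V(\theta)=-\frac{Z_V'(\theta)}{|V|\,Z_V(\theta)}=\int_{[0,\pi)}\cot(t-\theta)\,\nu_V(\dd t).
$$
The magnetization per site is $\ii a_V$. The partial fraction expansion of the cotangent gives
\begin{equation}\label{eq:stieltjes}
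a_V'(\theta)=\int_\R\frac{\nu_V(\dd t)}{(t-\theta)^2},
\qquad
\Im a_V(\theta+\ii\eta)=\int_\R\frac{\eta\,\nu_V(\dd t)}{(t-\theta)^2+\eta^2},
\end{equation}
where $\theta\in\R$ and $\eta>0$ in the second formula.

Let $V$ run through the cubes of $\Z^d$, or through the tori $(\Z/n\Z)^d$. For real $h$ the free energy converges, with the same limit in both cases~\cite[Chapter~3]{FV}. By Vitali's theorem, $a_V$ converges to an analytic function $a$ on the upper half-plane, and $\nu_V$ converges vaguely to a $\pi$-periodic measure $\nu=\nu_{d,\beta}$. The formulas~\eqref{eq:stieltjes} hold for $a$ and $\nu$ as well. We call $\nu$ the \emph{Lee--Yang measure} of $\Z^d$.

\subsection{Connection to the Curie--Weiss model}
On the complete graph with $n$ vertices and coupling $\beta/n$, the limit measure was identified by Kabluchko~\cite{K}. Up to a change of variable, it is the free unitary normal distribution. It has a continuous density, and for $\beta<1$ this density vanishes like a square root at the endpoints of its support. Local asymptotics for this model were obtained by Li, Hu and Wang~\cite{LHW}.

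It is natural to ask which of these features survive on $\Z^d$. Two predictions address this question; see~\cite[Section~1.3]{CHJR} and~\cite[Section~1]{BLR} for surveys. The first goes back to~\cite{LY} and says that $\nu$ has a density. The second concerns the range $\beta<\beta_c(d)$, where $\beta_c(d)$ is the critical inverse temperature. There the support of $\nu$ has a smallest positive point $\theta_c$, the \emph{Yang--Lee edge}. One expects
\begin{equation}\label{eq:sigma}
\nu([\theta_c,\theta_c+\eps])\asymp\eps^{1+\sigma},\qquad \eps\downarrow0,
\end{equation}
with an exponent $\sigma=\sigma(d)$ not depending on $\beta$. The Curie--Weiss value is $\sigma=1/2$. Fisher~\cite{F}, following numerical work of Kortman and Griffiths~\cite{KG}, argued that $\sigma=1/2$ for $d>6$ and that $\sigma<1/2$ for $d<6$. Cardy~\cite{Cardy} predicted $\sigma(2)=-1/6$, and numerical estimates of $\sigma(3)$ are close to $0.08$. The exact solution in one dimension~\cite{LY} has $\sigma(1)=-1/2$.

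\subsection{Earlier work on lattices}
For $d\geq2$ and very large $\beta$, the existence of a density was proved by Biskup, Borgs, Chayes, Kleinwaks and Koteck\'y~\cite{BBCKK}. The gap around the origin for all $\beta<\beta_c(d)$, and its identification with the limit of the first zero, are due to Jiang and Newman~\cite{JN}, building on work of Ott~\cite{Ott} and of Camia, Jiang and Newman~\cite{CJN}. Nishimori and Griffiths~\cite{NG} showed that the zeroes of a connected ferromagnet are simple. More complete descriptions are available for graphs with a recursive structure~\cite{BLR,CHJR}. They show that regularity of the limit measure is not automatic: on finite Cayley trees it is not absolutely continuous~\cite{CHJR}.

For the closely related matching polynomial, Ku and Chen~\cite{KC} proved that the zeroes are simple on connected vertex-transitive graphs. Ab\'ert, Csikv\'ari and Hubai~\cite{ACH} deduced that the limit measure on $\Z^d$ has no atoms. For lattice Schr\"odinger operators with an ergodic potential, the corresponding general result is the log-H\"older continuity of Craig and Simon~\cite{CS}.

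We know of no published modulus of continuity for $\nu$ when $d\geq2$ and $\beta\leq\beta_c(d)$. Nor do we know of a rigorous result which distinguishes the three-dimensional edge from the Curie--Weiss one.

\subsection{Summary of results}
Precise statements are given in Section~\ref{sec:main}. No small parameter enters any of them.
\begin{itemize}
\item[(a)] For all $d$ and $\beta$, the distribution function of $\nu$ is H\"older continuous with exponent $d/(d+1)$; see Theorem~\ref{theo:holder}.
\item[(b)] On a connected vertex-transitive graph, the zeroes are separated by at least a constant divided by the product of volume and diameter; see Theorem~\ref{theo:spacing}.
\item[(c)] On $\Z^3$ the square-root law fails at every $\beta<\beta_c(3)$; see Theorem~\ref{theo:edge} and Corollary~\ref{cor:edge}.
\item[(d)] On $\Z^4$ and $\Z^5$ the square-root law is incompatible with Gaussian behaviour of the two-point function; see Proposition~\ref{prop:hyper}.
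\end{itemize}
These results stop short of the two predictions. We do not prove that $\nu$ has a density. The gain in (c) is logarithmic, so it yields $\sigma(3)<1/2$ when $\sigma$ is understood as in~\eqref{eq:sigma}, but not when~\eqref{eq:sigma} is weakened to $\eps^{1+\sigma+o(1)}$.

\subsection*{Notation}
We write $\dist$ for the graph distance, $\diam V$ for the diameter of $V$, and $|I|$ for the length of an interval. Throughout,
$$
K=\coth(\beta/2).
$$
The symbols $c,c_1,c_2,\ldots$ denote positive constants depending only on $d$ and $\beta$, unless stated otherwise. The relation $f\asymp g$ means that $f/g$ is bounded above and below by such constants.

\section{Main results}\label{sec:main}

\subsection{H\"older continuity of the Lee--Yang measure}

\begin{theorem}\label{theo:holder}
Let $d\geq1$ and $\beta>0$. Every interval $I\subset\R$ with $|I|\leq1$ satisfies
$$
\nu(I)\leq 2\big(2d\sqrt K\,|I|\big)^{d/(d+1)}.
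$$
In particular, $\nu$ vanishes on all Borel sets of Hausdorff dimension smaller than $d/(d+1)$.
\end{theorem}

\begin{remark}
For $d=1$ the exponent $1/2$ is attained at the edge. For $d=2$ we obtain $2/3$, and Cardy's prediction says that the best exponent valid at all temperatures is at most $5/6$. As $d\to\infty$, the exponent tends to $1$, the value for the Curie--Weiss model.
\end{remark}

\subsection{Repulsion between the zeroes}
The same method controls individual zeroes in finite volume.

\begin{theorem}\label{theo:spacing}
Let $V$ be a finite, connected, vertex-transitive graph and let $\beta>0$. The zeroes of $Z_V$ are simple, and any two distinct zeroes $t,t'$ satisfy
$$
|t-t'|\geq\frac{\sqrt2}{|V|\sqrt{1+K(\diam V)^2}}.
$$
\end{theorem}

\begin{remark}
The mean spacing is $\pi/|V|$. On the torus $(\Z/n\Z)^d$ the bound is of order $n^{-d-1}$. For $d=1$ this is the true order, because the zeroes solve $\cos t=\sqrt{1-\eee^{-4\beta}}\cos\frac{(2j-1)\pi}{2n}$ with $j=1,\ldots,n$. On graphs of logarithmic diameter, the bound is within a logarithm of the mean spacing.
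\end{remark}

\subsection{The Yang--Lee edge}
Let now $0<\beta<\beta_c(d)$. The function $a$ continues analytically through the gap $(-\theta_c,\theta_c)$. The susceptibility in the field $\ii\theta$ is
\begin{equation}\label{eq:chi}
\chi(\theta)=a'(\theta)=\int_\R\frac{\nu(\dd t)}{(t-\theta)^2},\qquad 0\leq\theta<\theta_c.
\end{equation}
For the Curie--Weiss model, $\chi(\theta_c-\eps)\asymp\eps^{-1/2}$. Part (b) of the next theorem excludes this behaviour in three dimensions.

\begin{theorem}\label{theo:edge}
Let $0<\beta<\beta_c(d)$.
\begin{itemize}
\item[(a)] In every dimension, $\chi(\theta_c-\eps)\geq(2\eps)^{-1/2}$ for $0<\eps<\theta_c$.
\item[(b)] If $d\leq3$, then for all sufficiently small $\eps>0$,
$$
\chi(\theta_c-\eps)\geq c\,\eps^{-1/2}\log^{1/4}(1/\eps).
$$
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:edge}
Let $0<\beta<\beta_c(d)$. If $d\leq3$, then
$$
\limsup_{\eps\downarrow0}\frac{\nu([\theta_c,\theta_c+\eps])}{\eps^{3/2}\log^{1/4}(1/\eps)}>0.
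$$
In every dimension the same holds with the logarithm omitted. Consequently, if~\eqref{eq:sigma} holds, then $-\frac1{d+1}\leq\sigma\leq\frac12$, and $\sigma<\frac12$ for $d\leq3$.
\end{corollary}

\begin{proof}
Put $N(s)=\nu([\theta_c,\theta_c+s])$ and fix $s_0\in(0,1/\eee)$. Integration by parts in~\eqref{eq:chi} gives
\begin{equation}\label{eq:abel}
\chi(\theta_c-\eps)=\int_0^{s_0}\frac{2N(s)}{(s+\eps)^3}\,\dd s+O(1),\qquad\eps\downarrow0.
\end{equation}
Suppose that $N(s)\leq\delta s^{3/2}\log^p(1/s)$ on $(0,s_0]$, where $p\in\{0,1/4\}$. Splitting the integral at $s=\eps$, we bound it by $6\delta\eps^{-1/2}\log^p(1/\eps)$. By Theorem~\ref{theo:edge}, $\delta$ cannot be arbitrarily small. This proves the first two claims and the upper bounds on $\sigma$. The lower bound on $\sigma$ is contained in Theorem~\ref{theo:holder}.
\end{proof}

\begin{remark}
Part (a) is a mean-field bound of the kind given by the tree-graph inequalities of Aizenman and Newman~\cite{AN}. In part (b) we improve on the tree-graph inequality by adapting the cutset argument of Nash-Williams~\cite{NW}. The $j$-neighbourhood of a connected subset of $\Z^3$ has volume $O(j^2)$ per point, so the logarithm has the same origin as the recurrence of $\Z^2$.
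\end{remark}

\subsection{Dimensions four and five}
Let $G_\theta(y)$ be the truncated two-point function between $0$ and $y$ on $\Z^d$ in the field $\ii\theta$; see Section~\ref{subsec:mono}. It is non-negative and sums to $\chi(\theta)$. Gaussian behaviour at the edge would mean that $\sum_{|y|\leq r}G_\theta(y)$ reaches the order $r^2$ as $\theta\uparrow\theta_c$. For $d<6$, the following inequality shows that this cannot hold together with the square-root law. It is an analogue of the hyperscaling inequalities for percolation in~\cite{CC,T}.

\begin{proposition}\label{prop:hyper}
Let $0<\beta<\beta_c(d)$ and suppose that $\nu([\theta_c,\theta_c+\eps])=O(\eps^{3/2})$ as $\eps\downarrow0$. Then
$$
\sup_{0\leq\theta<\theta_c}\ \sum_{|y|\leq r}G_\theta(y)=O(r^{d/3}),\qquad r\to\infty.
$$
\end{proposition}

\section{Proofs of Theorems~\ref{theo:holder} and~\ref{theo:spacing}}\label{sec:proofs1}
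Both theorems follow from one statement. It says that a large density of zeroes at one place forces correlations over a proportionally large distance.

\begin{proposition}\label{prop:Gamma}
Let $V$ be a finite, connected, vertex-transitive graph. Let $\theta\in\R$ and $\eta>0$, and put $m=\Im a_V(\theta+\ii\eta)$. There is a function $\Gamma:V\times V\to[0,\infty)$ such that, for all $x,y\in V$,
\begin{align}
\Gamma(x,y)&\geq m^2-1-K\dist(x,y)^2,\label{eq:Gamma_lower}\\
\sum_{y\in V}\Gamma(x,y)&\leq\int_\R\frac{\eta^2\,\nu_V(\dd t)}{((t-\theta)^2+\eta^2)^2}.\label{eq:Gamma_upper}
\end{align}
\end{proposition}

\subsection{Proof of Theorems~\ref{theo:holder} and~\ref{theo:spacing} assuming Proposition~\ref{prop:Gamma}}

\begin{proof}[Proof of Theorem~\ref{theo:holder}]
Fix $\theta\in\R$ and $\eta>0$, and let $V=(\Z/n\Z)^d$. Suppose that $m\geq2$. By~\eqref{eq:Gamma_lower}, $\Gamma(0,y)\geq m^2/2$ whenever $\dist(0,y)\leq m/(2\sqrt K)$. We have $m\leq\coth\eta$ for every $n$. Hence, for large $n$, there are at least $(m/(2d\sqrt K))^d$ such points $y$. By~\eqref{eq:stieltjes}, the right-hand side of~\eqref{eq:Gamma_upper} is at most $m/\eta$. Since $\Gamma\geq0$, we obtain
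$$
\frac{m^2}2\Big(\frac m{2d\sqrt K}\Big)^d\leq\frac m\eta .
$$
Letting $n\to\infty$ gives
$$
\Im a(\theta+\ii\eta)\leq\max\Big\{2,\ (2/\eta)^{1/(d+1)}\big(2d\sqrt K\big)^{d/(d+1)}\Big\}.
$$
For $I=[\theta-\eta,\theta+\eta]$, formula~\eqref{eq:stieltjes} yields $\nu(I)\leq|I|\,\Im a(\theta+\ii\eta)$, and the asserted bound follows. The last claim is the mass distribution principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:spacing}]
List the real zeroes as $(t_j)_{j\in\Z}$, with multiplicities, and put $p_j=\eta/((t_j-\theta)^2+\eta^2)$. Then $m=|V|^{-1}\sum_jp_j$, and the right-hand side of~\eqref{eq:Gamma_upper} equals $|V|^{-1}\sum_jp_j^2$. Summing~\eqref{eq:Gamma_lower} over $y$, we get
\begin{equation}\label{eq:pairs}
\sum_{j\neq k}p_jp_k=\Big(\sum_jp_j\Big)^2-\sum_jp_j^2\leq|V|^2\big(1+K(\diam V)^2\big).
\end{equation}
If $t_j=t_k$ for some $j\neq k$, then the choice $\theta=t_j$ and $\eta\downarrow0$ contradicts~\eqref{eq:pairs}. Otherwise, take $\theta=(t_j+t_k)/2$ and $\eta=|t_j-t_k|/2$. Then $p_j=p_k=1/|t_j-t_k|$, and the left-hand side of~\eqref{eq:pairs} is at least $2/|t_j-t_k|^2$.
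\end{proof}

\subsection{A positive measure on clusters}\label{subsec:cluster}
In this subsection $V$ is any finite set, the couplings $J_{uv}=J_{vu}\geq0$ are arbitrary, and each site has its own field. For $U\subset V$ and $\theta\in\C^V$, let
$$
Z_U=2^{-|U|}\sum_{\sigma\in\{\pm1\}^U}\exp\Big\{\sum_{\{u,v\}\subset U}J_{uv}\sigma_u\sigma_v+\ii\sum_{x\in U}\theta_x\sigma_x\Big\},\qquad Z_\emptyset=1.
$$
By spin-flip symmetry, $Z_U$ is real for real $\theta$. Write $\partial_x=\partial/\partial\theta_x$ and, where $Z_U\neq0$,
$$
a_x^U=-\frac{\partial_xZ_U}{Z_U},\qquad G^U(x,y)=\partial_ya_x^U,\qquad b_x^U=1+(a_x^U)^2.
$$
Thus $G^U$ is the truncated two-point function. Note that $a_x^U$ and $G^U(x,y)$ vanish if $x\notin U$. Since $\partial_x^2Z_U=-Z_U$ for $x\in U$, we have
\begin{equation}\label{eq:diag}
G^U(x,x)=b_x^U,\qquad x\in U.
\end{equation}
We drop the superscript when $U=V$.

A \emph{current} on a set $C$ is a function $\mathbf n$ from the unordered pairs of distinct points of $C$ to $\{0,1,2,\ldots\}$. Its weight is $w(\mathbf n)=\prod_eJ_e^{\mathbf n(e)}/\mathbf n(e)!$. Its source set $\partial\mathbf n$ consists of the points $u$ for which $\sum_v\mathbf n(\{u,v\})$ is odd. For $x,y\in C\subset V$, define
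$$
W_{xy}(C)=\sum w(\mathbf n_1)w(\mathbf n_2).
$$
Here the sum is over pairs of currents on $C$ such that $\partial\mathbf n_1=\{x\}\triangle\{y\}$, $\partial\mathbf n_2=\emptyset$, and the support of $\mathbf n_1+\mathbf n_2$ connects $C$. These numbers are non-negative and do not depend on $\theta$. For $x=y$ they do not depend on $x$ either, and we denote them by $W(C)$.

The next lemma is a standard consequence of the switching lemma~\cite{GHS,A}, read as an identity between entire functions of the fields. It is the Ising counterpart of the Christoffel--Darboux formula of Heilmann and Lieb~\cite{HL}.

\begin{lemma}\label{lem:CD}
For all $\theta\in\C^V$ and $x,y\in V$,
\begin{equation}\label{eq:CD}
\partial_xZ_V\,\partial_yZ_V-Z_V\,\partial_x\partial_yZ_V=\sum_{C\ni x,y}W_{xy}(C)\,Z_{V\setminus C}^2.
\end{equation}
If $Z_V\neq0$, the left-hand side equals $Z_V^2\,G(x,y)$.
\end{lemma}

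\begin{proof}
Add a vertex $*$ with $J_{u*}=\ii\theta_u$ for $u\in V$. Expanding the exponentials gives the absolutely convergent series
$$
Z_V=\sum_{\partial\mathbf n=\emptyset}w(\mathbf n),\qquad
\partial_xZ_V=\ii\sum_{\partial\mathbf n=\{x,*\}}w(\mathbf n),\qquad
\partial_x\partial_yZ_V=-\sum_{\partial\mathbf n=\{x\}\triangle\{y\}}w(\mathbf n),
$$
over currents on $V\cup\{*\}$. The switching lemma states that
$$
\sum_{\substack{\partial\mathbf n_1=\{x,*\}\\ \partial\mathbf n_2=\{y,*\}}}w(\mathbf n_1)w(\mathbf n_2)
=\sum_{\substack{\partial\mathbf n_1=\{x\}\triangle\{y\}\\ \partial\mathbf n_2=\emptyset}}w(\mathbf n_1)w(\mathbf n_2)\,\ind\{y\text{ is connected to }*\},
$$
where connections refer to $\mathbf n_1+\mathbf n_2$. This holds separately for each value of $\mathbf n_1+\mathbf n_2$, hence also for complex couplings. So the left-hand side of~\eqref{eq:CD} is the last sum with ``connected'' replaced by ``not connected''.

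Now decompose according to the cluster $C$ of $y$. It contains $x$ and does not contain $*$. Both currents vanish between $C$ and its complement. Their restrictions to $C$ contribute $W_{xy}(C)$, and their restrictions to the complement are sourceless and contribute $Z_{V\setminus C}^2$.
\end{proof}

For real $\theta$, all terms in~\eqref{eq:CD} are non-negative. Fix $x,y\in V$, and let $\theta\in\R^V$ be such that $Z_V\neq0$ and $Z_{V\setminus C}\neq0$ for all $C\ni x,y$. For a function $f$ of the set $C$, put
$$
\E_{xy}[f]=\sum_{C\ni x,y}W_{xy}(C)\Big(\frac{Z_{V\setminus C}}{Z_V}\Big)^2f(C).
$$
This is integration against a positive measure of total mass $G(x,y)$. The effect of deleting $C$ on the site $z$ is measured by
$$
D_z=D_z(C)=a_z-a_z^{V\setminus C}.
$$
In particular, $D_z=a_z$ for $z\in C$.

\begin{lemma}\label{lem:identities}
For all $u,v,z\in V$,
\begin{align}
\partial_zG(x,y)&=2\,\E_{xy}[D_z],\label{eq:first}\\
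\partial_u\partial_vG(x,y)&=\E_{xy}\big[4D_uD_v+2G(u,v)-2G^{V\setminus C}(u,v)\big],\label{eq:second}\\
G(x,z)G(z,y)&=\E_{xy}\big[\ind_{z\in C}+D_z^2\big].\label{eq:product}
\end{align}
\end{lemma}

\begin{proof}
The logarithmic derivative of $Z_{V\setminus C}/Z_V$ in $\theta_z$ is $D_z$. Differentiating $G(x,y)=\E_{xy}[1]$ once and twice gives~\eqref{eq:first} and~\eqref{eq:second}.

By~\eqref{eq:diag}, we have
$$
G(z,z)-G^{V\setminus C}(z,z)=\ind_{z\in C}+D_z(2a_z-D_z),
$$
both for $z\in C$ and for $z\notin C$. Hence~\eqref{eq:second} with $u=v=z$ reads
$$
\partial_z^2G(x,y)=2\,\E_{xy}\big[\ind_{z\in C}+D_z^2\big]+4a_z\,\E_{xy}[D_z].
$$
On the other hand, by the symmetry of partial derivatives and~\eqref{eq:diag},
$$
\partial_z^2G(x,y)=\partial_x\partial_y(1+a_z^2)=2G(x,z)G(z,y)+2a_z\,\partial_zG(x,y).
$$
Comparing these formulas and using~\eqref{eq:first}, we obtain~\eqref{eq:product}.
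\end{proof}

\subsection{Proof of Proposition~\ref{prop:Gamma}}
We return to the graph $V$ with coupling $\beta$ on its edges. In this proof, $a_x$ and $G$ are evaluated at the uniform complex field $\theta+\ii\eta$. By transitivity, $a_x=a_V(\theta+\ii\eta)$ for every $x$. Put
$$
\rho(C)=\frac{Z_{V\setminus C}(\theta+\ii\eta)}{Z_V(\theta+\ii\eta)}.
$$
Lemma~\ref{lem:CD} gives $G(x,y)=\sum_CW_{xy}(C)\rho(C)^2$. Define
\begin{align}
G^+(x,y)&=\sum_{C\ni x,y}W_{xy}(C)\,|\rho(C)|^2,\notag\\
\Gamma(x,y)&=\sum_{C\ni x,y}W_{xy}(C)\,(\Im\rho(C))^2=\tfrac12\big(G^+(x,y)-\Re G(x,y)\big).\label{eq:Gamma_def}
\end{align}
Clearly $\Gamma\geq0$. Both sides of~\eqref{eq:Gamma_lower} and~\eqref{eq:Gamma_upper} are continuous in $\theta$. We may therefore exclude a discrete set of values and assume that $Z_U(\theta)\neq0$ for all $U\subset V$.

\medskip\noindent
\textit{Replacing $\eta$ by an additional vertex.}
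Let $\widetilde V=V\cup\{g\}$, where $g$ is coupled to each site of $V$ with strength $\eta$. Put real fields $\theta_x$ on $V$ and a real field $\theta_g$ at $g$. Summing over the spin at $g$ shows that, for $U\subset V$,
\begin{equation}\label{eq:ghost}
Z_{U\cup\{g\}}=\Re\big(\eee^{-\ii\theta_g}Z_U(\theta+\ii\eta)\big).
\end{equation}
Applying Lemma~\ref{lem:CD} to $U\cup\{g\}$ with $x=y=g$, we get
\begin{equation}\label{eq:modulus}
|Z_U(\theta+\ii\eta)|^2=\sum_{g\in C\subset U\cup\{g\}}W(C)\,Z_{U\setminus C}(\theta)^2.
\end{equation}

By~\eqref{eq:ghost}, $Z_{\widetilde V}=|Z_V(\theta+\ii\eta)|\cos\phi$ with $\phi=\theta_g-\arg Z_V(\theta+\ii\eta)$. For $x\in V$ we have $\partial_x\phi=\Im a_x$ and $\partial_x\log|Z_V(\theta+\ii\eta)|=-\Re a_x$. After differentiating, we set $\theta_x=\theta$ on $V$ and choose $\theta_g$ so that $\phi=0$. Let $\widetilde G$ be the two-point function of $\widetilde V$. Since $\widetilde G(g,g)=\cos^{-2}\phi$, we find for $x,y\in V$ that
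\begin{equation}\label{eq:tildeG}
\begin{aligned}
\widetilde G(g,g)&=1,&\qquad \widetilde G(x,y)&=\Re G(x,y)+m^2,\\
\widetilde G(g,x)&=m,&\qquad \partial_x\partial_y\widetilde G(g,g)&=2m^2.
\end{aligned}
\end{equation}
Moreover, $Z_{\widetilde V}=|Z_V(\theta+\ii\eta)|$, and $Z_{\widetilde V\setminus C}/Z_{\widetilde V}=\Re\rho(C)$ for $C\subset V$.

Let $\E$ denote $\E_{gg}$ for the system $\widetilde V$, and let $D_x$ refer to this system. As $\widetilde G(g,g)=1$, the symbol $\E$ is the expectation under a probability measure on sets $C\ni g$.

\medskip\noindent
\textit{$\Gamma$ is a Gram matrix.}
Expand $G^{V\setminus C}(x,y)$, taken at the real field $\theta$, by Lemma~\ref{lem:CD}. Then sum over $C$ by means of~\eqref{eq:modulus}. This gives
$$
\E\big[G^{V\setminus C}(x,y)\big]
=\frac1{Z_{\widetilde V}^2}\sum_{x,y\in C'\subset V}W_{xy}(C')\sum_{\substack{C\ni g\\ C\cap C'=\emptyset}}W(C)\,Z_{V\setminus(C\cup C')}(\theta)^2=G^+(x,y).
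$$
Therefore~\eqref{eq:second}, applied to $\widetilde G(g,g)$, and~\eqref{eq:tildeG} yield
$$
2m^2=4\,\E[D_xD_y]+2\Re G(x,y)+2m^2-2G^+(x,y).
$$
In view of~\eqref{eq:Gamma_def}, this means that
\begin{equation}\label{eq:gram}
\Gamma(x,y)=\E[D_xD_y].
\end{equation}

\medskip\noindent
\textit{Proof of the lower bound.}
Expand $\widetilde G(x,y)$ by Lemma~\ref{lem:CD}. The sets $C$ not containing $g$ contribute
$$
\sum_{x,y\in C\subset V}W_{xy}(C)(\Re\rho(C))^2=\Re G(x,y)+\Gamma(x,y).
$$
Let $\Omega(x,y)$ be the contribution of the remaining sets. By~\eqref{eq:tildeG},
\begin{equation}\label{eq:Omega}
\Omega(x,y)=\sum_{C\ni g,x,y}W_{xy}(C)\Big(\frac{Z_{\widetilde V\setminus C}}{Z_{\widetilde V}}\Big)^2=m^2-\Gamma(x,y).
\end{equation}
In particular, $0\leq\Omega(x,x)=\E[\ind_{x\in C}]\leq1$.

Suppose that $e=\{x,y\}$ is an edge of $V$ and that $x,y\in C$. We claim that $W_{xy}(C)\leq K\,W(C)$. Fix all values of $\mathbf n_1$ and $\mathbf n_2$ except $\mathbf n_1(e)$. If these values occur in $W_{xy}(C)$, then the sources determine the parity of $\mathbf n_1(e)$. Replacing $\mathbf n_1(e)$ by any positive integer of the opposite parity removes the sources and keeps $C$ connected, so it gives a term of $W(C)$. If the original parity is even, the sum over $\mathbf n_1(e)$ changes from at most $\cosh\beta$ to $\sinh\beta$. If it is odd, the sum changes from $\sinh\beta$ to $\cosh\beta-1$. Both ratios are at most $\coth(\beta/2)=K$, which proves the claim. Hence $\Omega(x,y)\leq K$ for neighbours $x,y$.

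By~\eqref{eq:gram} and~\eqref{eq:Omega}, all $x,y\in V$ satisfy
\begin{equation}\label{eq:metric}
\E\big[(D_x-D_y)^2\big]=2\Omega(x,y)-\Omega(x,x)-\Omega(y,y).
\end{equation}
For neighbours this is at most $2K$. By the triangle inequality in $L^2$ along a shortest path, it is at most $2K\dist(x,y)^2$ in general. Inserting this bound into~\eqref{eq:metric} gives $\Omega(x,y)\leq1+K\dist(x,y)^2$. By~\eqref{eq:Omega}, this is~\eqref{eq:Gamma_lower}.

\medskip\noindent
\textit{Proof of the upper bound.}
By Lemma~\ref{lem:CD} and~\eqref{eq:tildeG},
$$
m\,Z_{\widetilde V}^2=\sum_{C\ni g,x}W_{gx}(C)\,Z_{\widetilde V\setminus C}^2.
$$
For a pair of currents occurring in $W_{gx}(C)$, let $C'\subset V$ be the cluster of $x$ when $g$ is removed. We keep only the pairs in which $C'$ is joined to $g$ by a single unit of current, carried by $\mathbf n_1$ on some pair $\{y,g\}$. This unit has weight $\eta$. The currents on $C'$ contribute $W_{xy}(C')$, and the currents on $C\setminus C'$ contribute $W(C\setminus C')$. Summing over $C\setminus C'$ by~\eqref{eq:modulus}, we obtain
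$$
m\geq\eta\sum_{y\in V}G^+(x,y).
$$
By transitivity, $\sum_yG(x,y)=a_V'(\theta+\ii\eta)$. Thus~\eqref{eq:Gamma_def} and~\eqref{eq:stieltjes} give
$$
\sum_{y\in V}\Gamma(x,y)\leq\frac12\int_\R\Big(\frac1{(t-\theta)^2+\eta^2}-\Re\frac1{(t-\theta-\ii\eta)^2}\Big)\nu_V(\dd t).
$$
The right-hand side equals the integral in~\eqref{eq:Gamma_upper}. This proves Proposition~\ref{prop:Gamma}.\hfill$\Box$

\section{Proofs of Theorem~\ref{theo:edge} and Proposition~\ref{prop:hyper}}\label{sec:proofs2}
In this section $0<\beta<\beta_c(d)$, and $V$ is a finite subset of $\Z^d$ containing the origin, with free boundary conditions. We use the notation of Section~\ref{subsec:cluster}. All fields are real. They have the same value $\theta$ at all sites, unless stated otherwise.

\subsection{Monotonicity inside the gap}\label{subsec:mono}
We need two published results. Let $t_V$ be the smallest positive zero of~\eqref{eq:Z}.
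\begin{itemize}
\item[(M1)] \emph{Signs and monotonicity of Ursell functions}~\cite{Sh}, \cite[Theorem~1]{CJN}. For any finite ferromagnet, all non-constant Taylor coefficients of $-\log Z_V$ at $0\in\R^V$ are non-negative. They are non-decreasing in each coupling.
\item[(M2)] \emph{The first zero}~\cite[Theorem~1 and Proposition~1]{JN}. As $V\uparrow\Z^d$, the numbers $t_V$ decrease to the radius of analyticity of the free energy at zero field, and this radius is positive. The Taylor coefficients of the free energy are given by the sums of the infinite-volume Ursell functions over all arguments but one.
\end{itemize}
By~\eqref{eq:chi}, the radius in (M2) is the edge $\theta_c$.

On the diagonal, the series in (M1) converges for $|\theta|<t_V$. Since its coefficients are non-negative, it converges on the polydisk $\max_x|\theta_x|<t_V$. The series for $U\subset V$ is dominated termwise by the series for $V$. So for fields in $[0,t_V)^V$ all $Z_U$ are positive, and all derivatives of $-\log Z_U$ are non-negative and non-decreasing in $U$. In particular,
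\begin{equation}\label{eq:Dmono}
0\leq D_z(C)\leq D_z(C')\qquad\text{for }C\subset C'.
\end{equation}
For $0\leq\theta<\theta_c$, monotone convergence and (M2) give, as $V\uparrow\Z^d$,
\begin{equation}\label{eq:limits}
a_x^V\uparrow a(\theta),\qquad G^V(x,y)\uparrow G_\theta(y-x),\qquad \frac{\dd}{\dd\theta}\sum_yG^V(0,y)\uparrow\chi'(\theta).
\end{equation}
The second relation defines $G_\theta$, and $\sum_yG_\theta(y)=\chi(\theta)$.

\subsection{Deleting a set of sites}
Let $0<\theta<t_V$ and put
$$
A=\max_{x\in V}a_x^V,\qquad X=\max_{x\in V}\sum_{y\in V}G^V(x,y).
$$
By monotonicity, these numbers also bound the corresponding quantities for every $U\subset V$. If $\theta<\theta_c$, then $A\leq a(\theta)$ and $X\leq\chi(\theta)$.

\begin{lemma}\label{lem:one_site}
For $U\subset V$ and $w,z\in U$,
$$
\theta\,\frac{G^U(w,z)}{b_w^U}\leq a_z^U-a_z^{U\setminus\{w\}}\leq A\,\frac{G^U(w,z)}{b_w^U}.
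$$
\end{lemma}

\begin{proof}
We work in the system $U$ and drop the superscript. The middle expression is $D_z(\{w\})$. The measure $\E_{ww}$ has mass $b_w$ and lives on sets containing $w$. By~\eqref{eq:diag}, \eqref{eq:first} and~\eqref{eq:Dmono},
$$
2a_wG(w,z)=\partial_zG(w,w)=2\,\E_{ww}[D_z]\geq2b_w\,D_z(\{w\}).
$$
This is the upper bound.

For the lower bound, let $\theta_w$ vary in $[0,\theta]$ while the other fields stay fixed. We have $\partial_wG(w,z)=2a_wG(w,z)$ and $\partial_wb_w=2a_wb_w$. Hence $G(w,z)/b_w$ does not depend on $\theta_w$. The function $D_z(\{w\})$ is non-negative at $\theta_w=0$, and its derivative in $\theta_w$ is $G(w,z)\geq G(w,z)/b_w$. Integration completes the proof.
\end{proof}

For a non-empty set $C\subset V$ and $j\geq1$, define $S_j=\{z\in V:\dist(z,C)=j\}$, with the distance taken in $\Z^d$, and
$$
M(C)=\sum_{z\in V}D_z(C),\qquad Q(C)=\sum_{z\in V}D_z(C)^2,\qquad\Phi_j(C)=\sum_{z\in S_j}D_z(C).
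$$
The second estimate below is a version of Simon's inequality~\cite{Si} for the function $D_z(C)$.

\begin{lemma}\label{lem:flux}
We have $M(C)\leq AX|C|$ and, for every $j\geq1$,
\begin{equation}\label{eq:flux}
\sum_{z:\,\dist(z,C)\geq j}D_z(C)\leq\frac{AX}\theta\,\Phi_j(C).
\end{equation}
\end{lemma}

\begin{proof}
Write $C=\{w_1,\ldots,w_n\}$ and $U_k=V\setminus\{w_1,\ldots,w_{k-1}\}$. Put $g_k(z)=G^{U_k}(w_k,z)/b^{U_k}_{w_k}$. Deleting the points of $C$ one by one and applying Lemma~\ref{lem:one_site}, we get
\begin{equation}\label{eq:telescope}
\theta\sum_{k=1}^ng_k(z)\leq D_z(C)\leq A\sum_{k=1}^ng_k(z),\qquad z\in V.
\end{equation}
Since $\sum_zg_k(z)\leq X$, the first claim follows.

Let $\dist(z,C)\geq j$. Every connected set containing $w_k$ and $z$ meets $S_j$. The measure $\E_{w_kz}$ of the system $U_k$ lives on such sets. Therefore~\eqref{eq:product} gives
$$
G^{U_k}(w_k,z)\leq\sum_{v\in S_j}G^{U_k}(w_k,v)\,G^{U_k}(v,z).
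$$
Summing over these $z$, we obtain $\sum_{z:\,\dist(z,C)\geq j}g_k(z)\leq X\sum_{v\in S_j}g_k(v)$. Now sum over $k$ and use both sides of~\eqref{eq:telescope}.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:edge}, part (a)}
We first show that $\chi$ diverges at the edge. By~\eqref{eq:product}, $\sum_y\E_{xy}[|C|]\leq X^2$. Also $A^2\leq X$, by~\eqref{eq:diag}. Hence~\eqref{eq:first} and Lemma~\ref{lem:flux} give
$$
\frac{\dd}{\dd\theta}\sum_yG^V(x,y)=2\sum_y\E_{xy}[M]\leq2X^{7/2}.
$$
So $X^{-5/2}$ is a $5$-Lipschitz function on $(0,t_V)$. It tends to $0$ as $\theta\uparrow t_V$, because $X\geq a_V'(\theta)$. Thus $X\geq(5(t_V-\theta))^{-2/5}$. Letting $V\uparrow\Z^d$ and using (M2), we conclude that
\begin{equation}\label{eq:diverge}
\chi(\theta)\to\infty\qquad\text{as }\theta\uparrow\theta_c.
\end{equation}

Now fix $0<\theta<\theta_c$ and abbreviate $a=a(\theta)$, $b=1+a^2$ and $\chi=\chi(\theta)$. Let $\bE=\sum_{y\in V}\E_{0y}$. This is a positive measure on connected sets containing the origin. By~\eqref{eq:first} and~\eqref{eq:limits},
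\begin{equation}\label{eq:chi_prime}
\chi'(\theta)=\lim_{V\uparrow\Z^d}2\,\bE[M].
\end{equation}
We also have
\begin{equation}\label{eq:moments}
\bE[1]\leq\chi,\qquad\bE[Q]\leq\chi^2,\qquad\limsup_{V\uparrow\Z^d}\bE[|C|]\leq\frac{\chi^2}b.
\end{equation}
The first bound is clear, and the second follows by summing~\eqref{eq:product}. For the third, note that $\ind_{z\in C}+D_z^2=b_z^V$ when $z\in C$. So~\eqref{eq:product} gives $\bE[|C|]\leq\chi\sum_zG^V(0,z)/b_z^V$, and dominated convergence applies.

Lemma~\ref{lem:flux} now yields $\chi'\leq2a\chi^3/b\leq\chi^3$, that is, $(\chi^{-2})'\geq-2$. Integrating from $\theta$ to $\theta_c$ and using~\eqref{eq:diverge}, we obtain $\chi^{-2}\leq2(\theta_c-\theta)$.\hfill$\Box$

\subsection{Proof of Theorem~\ref{theo:edge}, part (b)}
Let $d\leq3$. By~\eqref{eq:diverge}, we may assume that $\theta\geq\theta_c/2$ and $\chi\geq4$. Put $R=\lfloor\sqrt\chi\rfloor$. We bound $M(C)$ for each connected set $C$ separately.

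\medskip\noindent
\textit{The volume of a neighbourhood.}
If $C$ is connected and $1\leq j\leq|C|$, then
\begin{equation}\label{eq:volume}
\#\{z\in\Z^d:\dist(z,C)\leq j\}\leq375\,|C|\,j^2.
\end{equation}
Indeed, going around a spanning tree gives a walk of fewer than $2|C|$ steps which visits all of $C$. Mark every $j$-th point of this walk. There are at most $3|C|/j$ marked points. The balls of radius $2j$ around them cover the set in~\eqref{eq:volume}, and each ball has at most $(5j)^3$ points.

\medskip\noindent
\textit{Large clusters.}
Suppose that $|C|\geq R$, and let $\Phi=\min_{1\leq j\leq R}\Phi_j(C)$. We claim that
\begin{equation}\label{eq:NW}
\Phi\leq c_1\sqrt{\frac{|C|\,Q(C)}{\log\chi}}.
\end{equation}
We may assume that $\Phi>0$, so that $S_1,\ldots,S_R$ are non-empty. These sets are disjoint, and the Cauchy--Schwarz inequality on each of them gives
$$
Q(C)\geq\sum_{j=1}^R\frac{\Phi_j(C)^2}{|S_j|}\geq\Phi^2\sum_{j=1}^R\frac1{|S_j|}.
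$$
If $2k-1\leq R$, then the Cauchy--Schwarz inequality and~\eqref{eq:volume} give
$$
\sum_{j=k}^{2k-1}\frac1{|S_j|}\geq\frac{k^2}{\sum_{j=k}^{2k-1}|S_j|}\geq\frac1{1500\,|C|}.
$$
Taking $k=1,2,4,\ldots$ produces $\lfloor\log_2(R+1)\rfloor\geq\frac14\log_2\chi$ disjoint blocks of indices. This proves~\eqref{eq:NW}.

Let $j\leq R$ be an index at which $\Phi_j(C)=\Phi$. The sites at distance at least $j$ from $C$ contribute at most $(a\chi/\theta)\Phi$ to $M(C)$, by~\eqref{eq:flux}. The other sites contribute at most $R\sqrt{375\,|C|\,Q(C)}$, by the Cauchy--Schwarz inequality and~\eqref{eq:volume}. Therefore
\begin{equation}\label{eq:large}
M(C)\leq c_2\Big(\frac{a\chi}{\sqrt{\log\chi}}+\sqrt\chi\Big)\sqrt{|C|\,Q(C)}.
\end{equation}

\medskip\noindent
\textit{Small clusters.}
If $|C|<R$, then the first bound of Lemma~\ref{lem:flux} gives
\begin{equation}\label{eq:small}
M(C)\leq a\chi|C|\leq a\chi^{5/4}\sqrt{|C|}.
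\end{equation}

\medskip\noindent
\textit{The differential inequality.}
By~\eqref{eq:moments} and the Cauchy--Schwarz inequality,
$$
\limsup_{V\uparrow\Z^d}\bE\big[\sqrt{|C|\,Q}\,\big]\leq\frac{\chi^2}{\sqrt b},\qquad
\limsup_{V\uparrow\Z^d}\bE\big[\sqrt{|C|}\,\big]\leq\frac{\chi^{3/2}}{\sqrt b}.
$$
Insert~\eqref{eq:large} and~\eqref{eq:small} into~\eqref{eq:chi_prime}. Since $\max\{a,1\}\leq\sqrt b$, we arrive at
$$
\chi'\leq2c_2\Big(\frac{\chi^3}{\sqrt{\log\chi}}+\chi^{5/2}\Big)+2\chi^{11/4}\leq\frac{c_3\,\chi^3}{\sqrt{\log\chi}}.
$$
This holds for all $\theta$ sufficiently close to $\theta_c$. In view of~\eqref{eq:diverge}, integration gives
$$
\theta_c-\theta\geq\frac1{c_3}\int_{\chi(\theta)}^\infty\frac{\sqrt{\log u}}{u^3}\,\dd u\geq\frac{\sqrt{\log\chi(\theta)}}{2c_3\,\chi(\theta)^2}.
$$
By part (a), $\log\chi(\theta_c-\eps)\geq\frac12\log\frac1{2\eps}$. The last two inequalities imply the assertion.\hfill$\Box$

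\subsection{Proof of Proposition~\ref{prop:hyper}}
By~\eqref{eq:first}, the Cauchy--Schwarz inequality for $\E_{0y}$, and~\eqref{eq:product},
$$
\frac{\dd}{\dd\theta}G^V(0,y)\leq2\sqrt{G^V(0,y)}\sum_z\sqrt{G^V(0,z)\,G^V(z,y)}\leq2\chi(\theta)\sqrt{G^V(0,y)}.
$$
Integrate, recall that $\chi=a'$, and let $V\uparrow\Z^d$. For $0\leq\theta_1\leq\theta<\theta_c$, this gives
\begin{equation}\label{eq:sqrtG}
\sqrt{G_\theta(y)}\leq\sqrt{G_{\theta_1}(y)}+a(\theta)-a(\theta_1).
\end{equation}
By the hypothesis and~\eqref{eq:abel}, $\chi(\theta_c-\eps)=O(\eps^{-1/2})$. For large $r$, choose $\theta_1=\theta_c-r^{-2d/3}$. Then $\chi(\theta_1)=O(r^{d/3})$, and $a(\theta)-a(\theta_1)=O(r^{-d/3})$ uniformly in $\theta\in[\theta_1,\theta_c)$. Squaring~\eqref{eq:sqrtG} and summing over $|y|\leq r$, we obtain
$$
\sum_{|y|\leq r}G_\theta(y)\leq2\chi(\theta_1)+O\big(r^d\cdot r^{-2d/3}\big)=O(r^{d/3}).
$$
For $\theta<\theta_1$, the sum is at most $\chi(\theta_1)$ by monotonicity.\hfill$\Box$

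\end{document}
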